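\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\medskip\noindent{\sc Remark.} }

\begin{document}

\title{Steiner systems with large blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Steiner system $S(t,k,v)$ is a family of $k$-subsets of a $v$-set which covers each $t$-subset exactly once. Keevash proved that the obvious divisibility conditions suffice for existence when $v$ is large in terms of $k$ and $t$. His explicit threshold is exponential in a power of $k$. In this article, we show that $v \ge \exp(C(\log k)^3)$ is enough, where $C$ depends only on $t$.
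\end{abstract}

\maketitle

\section{Introduction}

A \emph{Steiner system} $S(t,k,v)$ consists of $v$ \emph{points} and a family of $k$-sets of points, called \emph{blocks}, such that any $t$ points lie in exactly one block. The integer $t$ is the \emph{strength}. For example, the $4$-subsets of $\F_2^3$ with sum zero form an $S(3,4,8)$. With vectors read as binary numerals, its blocks are as follows.
$$\begin{array}{|ccccccc|}
\hline
0123&0145&0167&0246&0257&0347&0356\\
4567&2367&2345&1357&1346&1256&1247\\
\hline
\end{array}$$

Counting the blocks through $i$ points shows that an $S(t,k,v)$ requires
\begin{equation}
\label{div}
\binom{v-i}{t-i} \equiv 0 \pmod{\tbinom{k-i}{t-i}} \qquad (0 \le i<t).
\end{equation}
Wilson \cite{W75} proved that (\ref{div}) is sufficient when $t=2$ and $v$ is large in terms of $k$. Keevash \cite{K14} did the same for every $t$. Further proofs are due to Glock, K\"uhn, Lo and Osthus \cite{GKLO}, to Delcourt and Postle \cite{DP}, and again to Keevash \cite{K24}.

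Our concern is how large $v$ needs to be. For fixed $t \ge 2$, Fisher's inequality forces $v$ to be at least quadratic in $k$, unless $v=k$. In the other direction, \cite{K24} gives an explicit threshold whose logarithm is bounded by a power of $k$, and we know of no better bound for $t \ge 3$. So the general existence theory allows blocks only as large as a power of $\log v$. Kuperberg, Lovett and Peled \cite{KLP} treat much larger blocks, but their designs cover each $t$-set many times. The difficulty for Steiner systems is that a random half of the $t$-sets spans no block at all until $v$ is exponential in $k^{t-1}$. Below that size, one cannot expect to choose most of the blocks by a random greedy process.

Our main result reduces the threshold to a quasi-polynomial in $k$, at every strength.

\begin{thm}
\label{main}
For each $t \ge 2$ there is a constant $C$ such that an $S(t,k,v)$ exists whenever $k>t$, $v \ge \exp(C(\log k)^3)$, and $(\ref{div})$ holds.
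\end{thm}

Equivalently, the block size may be as large as $\exp(c(\log v)^{1/3})$. The proof does not use any earlier existence theorem for Steiner systems.

Our construction shares some tools with the work of Dukes and van Bommel \cite{DvB} on orthogonal latin squares with large holes. They weight truncated transversal designs, glue finite field templates along the blocks of a master design, and leave a hole to be filled separately. They also recall that a hole of the largest possible size meets every block, so that deleting it lowers the block size by one. In Section 3 we construct such extremal designs at every strength, and use them with truncation and weighting to reach block size $k$. These templates are glued together in Section 4, covering all but a few $t$-sets. Sections 5 to 7 develop the tools for covering the rest, borrowing ideas on absorption from \cite{DP,K14,K24}. Section 8 contains the proof of Theorem~\ref{main} and some remarks.

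\section{Background on block designs}

An \emph{$r$-graph} is a family of $r$-sets, called \emph{edges}. We have $r=t$ except in Section 5, where $r \le t$. A \emph{clique} is a set of $k_r:=k-t+r$ points all of whose $r$-subsets are edges. Graphs and cliques are identified with the indicator vectors of their edge sets, and all vectors have integer entries. A graph is \emph{decomposable} if it is a sum of cliques.

The \emph{load} of a list of sets is the largest number of its members, counted with repetition, that contain a given $(r-1)$-set. The load of the edges of $G$ is written $\Delta(G)$. On $w$ points, if a list of edges or cliques has load $\Delta$, then a $j$-set with $j<r$ lies in at most $\Delta w^{r-1-j}$ of its members.

A vector $J$ on the $r$-sets is \emph{divisible} if $\binom{k_r-i}{r-i}$ divides $\sum_{e \supseteq A} J(e)$ for each $i$-set $A$, $0 \le i \le r$. Integer combinations of cliques are divisible, and the converse is classical.

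\begin{thm}[Graver and Jurkat \cite{GJ}, Wilson \cite{W73}]
\label{gjw}
On at least $k_r+r$ points, every divisible vector is an integer combination of $k_r$-sets.
\end{thm}

We need one case with a bound on the coefficients. Put $N:=\prod_{i=0}^t \binom{k-t+i}{i}$.

\begin{lemma}
\label{decode}
If $e$ is a $t$-subset of a $(k+t)$-set, then $Ne$ is an integer combination of the $k$-subsets, with coefficients of absolute value at most $k^{O(1)}$.
\end{lemma}

\begin{proof}
For $0 \le j \le t$, add up the $k$-subsets whose complement meets $e$ in $j$ points. At an edge meeting $e$ in $i$ points, this sum has value $\binom{t-i}{j}\binom{k-t+i}{t-j}$. These values vanish for $i+j>t$ and form a matrix of determinant $\pm N$. Apply Cramer's rule.
\end{proof}

Let $K_u(m)$ be the $t$-graph on $u$ \emph{groups} of $m$ points whose edges meet each group at most once. A \emph{group divisible design} (GDD) of type $m^u$ is a partition of $K_u(m)$ into complete subgraphs, its \emph{blocks}. It is a \emph{transversal design} if all blocks have size $u$. Suppose $z_1,\dots,z_u$ lie in a commutative ring and their differences are units. Then, for any finite module $V$, the polynomials $f$ of degree less than $t$ with coefficients in $V$ give a transversal design of type $|V|^u$, with blocks $\{(i,f(z_i)): i \in [u]\}$.

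\begin{lemma}[Weighting; see \cite{W74}]
\label{weight}
Suppose there is a GDD of type $g^u$ and, for each of its block sizes $j$, a GDD of type $m^j$ with block sizes in a set $K$. Then there is a GDD of type $(gm)^u$ with block sizes in $K$.
\end{lemma}

\begin{proof}
Replace each point by $m$ points and each block by the corresponding GDD.
\end{proof}

From now on $t \ge 2$ is fixed, $k>t$, and $v \ge \exp(C(\log k)^3)$. All constants, explicit or implied, depend only on $t$, and $C$ is chosen last. Put $\kappa:=k\log v$. A quantity is \emph{small} if it is at most $\exp(O((\log \kappa)^3))$. The letter $\Lambda$ denotes a small quantity, which may change from one occurrence to the next. For any constant $\delta>0$ we have $\Lambda \le v^\delta$ once $C$ is big enough. An integer $w$ is \emph{large} if $v^c \le w \le v$ for a constant $c>0$.

An event is \emph{likely} if it fails with probability $\exp(-\Omega((\log v)^2))$. An intersection of $v^{O(1)}$ likely events is likely. Besides the Chernoff bounds and the bounded differences inequality \cite{McD}, we use the following estimate.

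\begin{lemma}
\label{tail}
Let random variables $Y_i \in [0,B]$ be revealed in turn. Suppose their conditional expectations are bounded by fixed numbers with sum $\mu$. Then it is likely that $\sum Y_i \le \Lambda(\mu+B)$.
\end{lemma}

\begin{proof}
Since $e^y \le 1+2y$ on $[0,1]$, the mean of $\exp(\sum Y_i/B)$ is at most $\exp(2\mu/B)$. By Markov's inequality, $\sum Y_i \le 2\mu+B(\log v)^2$ is likely.
\end{proof}

\section{Group divisible designs from large holes}

The aim of this section is a supply of templates with any number of groups.

\begin{thm}
\label{gdd}
For each $U \ge k$ there is an $m \le \exp(O((\log U)^3))$ such that $K_u(m)$ is decomposable for all $u$ with $k \le u \le U$.
\end{thm}

We use two kinds of ingredient. The first lowers the block size by exactly one.

\begin{lemma}
\label{trace}
Let $\ell=u-t \ge 2$, $2^a \ge u$ and $g=\ell^{at}$. There is a GDD of type $g^u$ with block size $u-1$. There is also a transversal design of type $g^j$ for $t \le j \le u$.
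\end{lemma}

\begin{proof}
By the Chinese remainder theorem, there is a monic $\varphi \in \Z_\ell[\tau]$ of degree $a$ which is irreducible modulo every prime factor of $\ell$. Let $\cO=\Z_\ell[\tau]/(\varphi)$. Choose distinct $z_1,\dots,z_u \in \cO$ with all coefficients in $\{0,1\}$. Their differences are nonzero in every residue field, hence are units. The module $\cO^t$ now gives the transversal designs.

Put $\mathbf a_i=(1,z_i,\dots,z_i^{t-1})^\top$, so that any $t$ of these vectors form a basis of $\cO^t$. Let $s$ run over coset representatives of $\Z_\ell$ in the additive group of $\cO$. For each $s$, each $l \in [u]$, and each $t \times t$ matrix $M$ over $\cO$ with $\tr M=s+l$, take the block
$$\{(i,M\mathbf a_i-\mathbf a_i): i<l\} \cup \{(i,M\mathbf a_i): i>l\}$$
on $[u] \times \cO^t$.

Consider an edge $\{(i,\mathbf x_i): i \in I\}$, and let $M_0$ be the matrix with $M_0\mathbf a_i=\mathbf x_i$ for $i \in I$. For each $l \notin I$, exactly one matrix $M$ puts the edge in the displayed set. In the basis $(\mathbf a_i)_{i \in I}$, the matrix $M-M_0$ is diagonal, with entry $1$ for $i<l$ and $0$ for $i>l$. So the trace condition reads
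$$\tr M_0=s+l-|\{i \in I: i<l\}|.$$
The integer $l-|\{i \in I:i<l\}|$ is the position of $l$ in $[u] \setminus I$, and so takes each value $1,\dots,\ell$ once. Hence exactly one pair $(s,l)$ satisfies the condition.
\end{proof}

\rk
For $t=2$, the blocks missing group $l$ split into classes, each partitioning the other groups. The classes are the cosets of the module of traceless matrices that preserve $\cO\mathbf a_l$. Adding a point to group $l$ for each class gives $u-2$ incomplete orthogonal latin squares whose hole is as large as possible in the sense of \cite{DvB}. Linear algebra was used earlier to spread blocks over inflated points by Wilson, and by Blanchard \cite{Bl} at higher strength.
\medskip

The second ingredient lowers the block size faster, but less precisely.

\begin{lemma}
\label{trunc}
There is a constant $C_0$ with the following property. Let $U \ge C_0$, $U^3 \le g \le 2U^3$, $u \le U$, and $d:=u-k \ge C_0\log U$. Then there is a GDD of type $g^u$ with block sizes between $k$ and $k+4d/5$.
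\end{lemma}

\begin{proof}
We choose a prime $p$ with $0.4d \le u(1-g/p) \le 0.6d$. This confines $p$ to a subinterval of $[g,5U^3]$ of length at least $U^2/5$. Such a prime exists, since $[x-x^{0.525},x]$ contains a prime for all sufficiently big $x$ \cite{BHP}. Truncate the groups of a transversal design of type $p^u$ to independent random $g$-subsets. The number of points lost by a block is binomial with mean between $0.4d$ and $0.6d$. It lies outside $[d/5,d]$ with probability $e^{-\Omega(d)}$. For suitable $C_0$, a union bound over the $p^t$ blocks finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gdd}]
We may assume $U \ge C_0$. Fix a prime $g \in [U^3,2U^3]$ and start with a single block of size $u$. Apply Lemma~\ref{weight} repeatedly with weight $g$. Use Lemma~\ref{trunc} for blocks of size at least $k+C_0\log U$, and transversal designs for the other blocks. After $O(\log U)$ rounds, all block sizes lie between $k$ and $u_1:=\min(U,\lfloor k+C_0\log U\rfloor)$.

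Let $a=\lceil\log_2U\rceil$. For $j=u_1,u_1-1,\dots,k+1$ in turn, give weight $(j-t)^{at}$. By Lemma~\ref{trace}, we can replace the blocks of size $j$ by blocks of size $j-1$ and keep all smaller sizes unchanged. At the end, every block has size $k$. We have used $O(\log U)$ weights, each at most $\exp(O((\log U)^2))$, and the same sequence of weights works for every $u$.
\end{proof}

\section{Packings with a sparse leave}

We now cover almost all edges by inflated templates. Put $u_0:=\lceil\kappa^{10t}\rceil$.

\begin{thm}
\label{patches}
There exist a small integer $m$, a small prime $q$, an $\F_q$-space $V$ of large size, and edge-disjoint subgraphs of the complete $t$-graph on $v$ points, called \emph{patches}, such that:
\begin{itemize}
\item each patch is a copy of $K_u(m|V|)$ for some $u \ge u_0/2$, where $um \le q$ and $K_u(m)$ is decomposable; and
\item the graph $L$ of edges in no patch has $\Delta(L) \le v^{1-c}$ for a constant $c>0$.
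\end{itemize}
\end{thm}

A \emph{packing} is a family of blocks, any two of which share fewer than $t$ points. Its \emph{leave} is the graph of uncovered edges. A transversal design is not a good enough packing for us, because it misses every edge through two points of one group. The next lemma repairs this.

\begin{lemma}
\label{pack}
Let $w$ be large, let $p$ be prime, and suppose $b:=w/p$ satisfies $(\log v)^3 \le b \le w^{1/(10t)}$. There is a packing on $w$ points whose block sizes are within $b^{5/6}$ of $b$ and whose leave has load at most $w^{9/10}$.
\end{lemma}

\begin{proof}
Split the points into at most $\lceil\sqrt w\rceil$ columns, each of size at most $\lceil\sqrt w\rceil$. Index the columns by distinct elements $z \in \F_p$, and give the points of each column distinct labels in $\F_p$. The \emph{repeated part} of a set consists of its points that share a column with another of its points. Call $S$ \emph{closed} if $|S|<t$ and $S$ equals its repeated part. In particular, the empty set is closed.

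For each closed $S$ we independently form a family $\cB_S$. In each column missing $S$, shift all labels by one random element of $\F_p$, independently for different columns. Each polynomial $f$ of degree less than $t-|S|$ gives a block. It consists of $S$ and, from each column $z$ missing $S$, the point with shifted label $f(z)$, if there is one. By Chernoff's bound, it is likely that all block sizes are as stated. In the estimates below we therefore disregard blocks with more than $2b$ points.

Two blocks of $\cB_S$ share fewer than $t$ points. An edge inside a block of $\cB_S$ is \emph{native} to that block if it contains $S$, and \emph{foreign} otherwise. A native edge has repeated part $S$, so no edge is native to two blocks. Delete every block containing an edge which is foreign to some other block. The surviving blocks form a packing.

Fix a $(t-1)$-set $T$. A family $\cB_S$ has foreign edges through $T$ only if $j:=|S\setminus T| \ge 1$. Then $|T \setminus S|=t-|S|+j-1$, so at most one block of $\cB_S$ contains $T$, and this happens with probability at most $p^{1-j}$. There are $O(w^{j-1/2})$ closed sets $S$ with a given $j$. Thus the expected number of foreign edges through $T$ is $O(b^t\sqrt w)$, and each family contributes at most $2b$. By Lemma~\ref{tail}, it is likely that the graph of foreign edges has load at most $w^{2/3}$.

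Now let $S$ be the repeated part of $T$. Condition on all families other than $\cB_S$, assuming this load bound for their foreign edges. Condition also on the shifts of $\cB_S$ in the columns meeting $T$. There are $p$ blocks of $\cB_S$ through $T$, and they cover every point in the columns missing $T$. A given one contains a foreign edge of another family with probability
$$O\Big(\sum_{j=1}^t w^{2/3}w^{j-1}p^{-j}\Big)=O(b^tw^{-1/3}) \le w^{-1/5},$$
where $j$ counts the points of the edge outside $T$. Changing one of the $O(\sqrt w)$ remaining shifts alters $O(\sqrt w)$ of these $p$ blocks. By the bounded differences inequality, it is likely that at most $pw^{-1/5}+w^{3/4}\log v$ of them are deleted. The number of uncovered edges through $T$ is then at most
$$2b(pw^{-1/5}+w^{3/4}\log v)+t\lceil\sqrt w\rceil \le w^{9/10}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{patches}]
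Take $m$ from Theorem~\ref{gdd} with $U=4u_0$, and a prime $q \in [Um,2Um]$. Both are small. Lemma~\ref{pack} and Bertrand's postulate give a master packing on $v$ points with $v^{1/(10t)}/2 \le b \le v^{1/(10t)}$. Choose $V$ with $\sqrt b/q<|V| \le \sqrt b$. The integer $w_0:=\lfloor (b-b^{5/6})/(m|V|)\rfloor$ is large, so Lemma~\ref{pack} also gives a packing on $w_0$ points with block sizes between $u_0/2$ and $4u_0$. Give each of its points weight $m|V|$, turning its blocks into edge-disjoint patches.

Place a copy of this configuration on each master block, using independent random injections. An edge of a master block misses all patches with probability $O(b^{-1/6}+w_0^{-1/10})$. Each master block contributes at most $2b$ such edges through a given $(t-1)$-set. Lemma~\ref{tail} and the bound on the master leave give the bound on $\Delta(L)$.
\end{proof}

We fix these patches for the rest of the article. A \emph{host} is a patch, or a complete graph on a large number of points. In the latter case we regard single points as groups. So every host has at least $u_0/2$ groups, all of the same size.

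\section{Signed designs with bounded load}

In this section the strength is any $r$ with $1 \le r \le t$. We show that a short list of cliques generates all divisible vectors on a sparse graph. Part (c) is included only for the induction.

\begin{thm}
\label{signed}
There is a constant $\beta>0$ with the following property. Let $R$ be an $r$-graph on $w$ points, where $w$ is large. There is a random list $\cG$ of $k_r$-sets such that:
\begin{enumerate}
\item[(a)] every divisible vector supported on $R$ is an integer combination of $\cG$;
\item[(b)] $\cG$ has load at most $\Lambda(\Delta(R)+w^{1-\beta})$; and
\item[(c)] if $|A|<t$, the expected number of members containing $A$ is at most
$$\Lambda\Big(\sum_{e \in R}w^{-|A\setminus e|}+w^{r-\beta-|A|}\Big).$$
\end{enumerate}
\end{thm}

We first move $R$ onto a fixed sparse graph, and then into a subset of the points. Delcourt and Postle \cite{DP} use reductions of both kinds.

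\begin{lemma}
\label{core}
Let $G$ be a host on $w$ points. There exist $H \subseteq G$ with $\Delta(H) \le w^{1-1/(3t)}$ and, for each edge $f$ of $G$, a clique $Q_f \supset f$ whose other edges lie in $H$. Moreover, the list of all $Q_f$ has load at most $\Lambda w$.
\end{lemma}

\begin{proof}
Let $s=\lceil w^{1/(2t)}\rceil$. Split the points into $O(w/s)$ cells of size at most $s$, refining the groups if $G$ is a patch. The \emph{type} of an edge is the multiset of cells of its points. For each type $I$, independently choose a random set $W_I$ of $k-t$ points from distinct groups, none of which meets a cell of $I$. Put $Q_f=f \cup W_I$ for $f$ of type $I$. Let $H$ be the union of the graphs $Q_f-f$.

Fix an $(r-1)$-set $T$. There are $O(w/s)$ types of edges through $T$, and each gives at most $k$ edges of $H$ through $T$. Any other contribution comes from a type $I$ for which $T \cap W_I$ has some size $j \ge 1$. Given this intersection, there are $O((w/s)^{j+1})$ possible types. Each has that intersection with probability at most $\Lambda w^{-j}$, and then gives at most $\Lambda s$ edges. By Lemma~\ref{tail}, it is likely that $\Delta(H) \le \Lambda(w/s+s)$.

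Similarly, the expected number of $f$ with $T \subset Q_f$ is at most $\sum_j \Lambda w^{j+1}w^{-j} \le \Lambda w$. Each type contributes at most $s^r \le w$, so Lemma~\ref{tail} applies again.
\end{proof}

Given $R \subseteq G$, choose independent uniformly random cliques $P_e \supset e$ of $G$ for $e \in R$. Let $\cL(R)$ be the list of the $P_e$, together with the $Q_f$ for all edges $f \ne e$ of each $P_e$.

\begin{lemma}
\label{focus}
Every vector supported on $R$ differs from one supported on $H$ by an integer combination of $\cL(R)$. It is likely that $\cL(R)$ has load at most $\Lambda\Delta(R)$.
\end{lemma}

\begin{proof}
The first claim follows from $e-P_e+\sum_f Q_f=\sum_f(Q_f-f)$. For the second, fix an edge $f$. The expected number of $e \ne f$ with $f \subset P_e$ is at most
$$\sum_{j<r}\Lambda\,\Delta(R)w^{r-1-j}\,w^{-(r-j)} \le \Lambda\Delta(R)/w,$$
where $j=|e \cap f|$. Fix an $(r-1)$-set $T$. If $T \subset P_e$, then $P_e$ has an edge $f \ne e$ through $T$, and so $T \subset Q_f$. At most $\Lambda w$ edges $f$ have $T \subset Q_f$. So the expected number of members through $T$ is at most $\Lambda\Delta(R)$. Each $e$ contributes at most $\Lambda$, and we apply Lemma~\ref{tail}.
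\end{proof}

\begin{lemma}
\label{dense}
On $w$ points, where $k_r+r \le w \le v$, there is a list of $k_r$-sets of load at most $\Lambda w$ which generates all divisible vectors.
\end{lemma}

\begin{proof}
We use induction on $r$, noting that a single set generates everything at strength $0$. Take all $k_r$-subsets of the first $k_r+r$ points. For each later point $x$, take a list of strength $r-1$ on the points before $x$, permute those points at random, and add $x$ to each member.

Consider a divisible vector whose support has last point $x$. Its entries on edges through $x$ form a divisible vector of strength $r-1$, so the members added for $x$ can cancel them. Continuing downwards, we finish with Theorem~\ref{gjw}.

Each $x$ contributes at most $\Lambda w$ members through an $(r-1)$-set $T$. The list for $x$ has at most $\Lambda x^{r-1}$ members, so for $x \notin T$ its expected contribution is at most $\Lambda$. Now use Lemma~\ref{tail}.
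\end{proof}

\begin{proof}[Proof of Theorem~\ref{signed}]
We use induction on $r$. Let $\gamma \le 1/(3t)$ be a constant which serves as $\beta$ for all smaller positive strengths. Put $\epsilon=\gamma/(2t^2)$ and $\beta=\epsilon/2$. Apply Lemma~\ref{core} to the complete $r$-graph. We first find a list $\cG_0$ of load at most $w^{1-\beta}$ which generates all divisible vectors on $H$.

Fix a set $W$ of $\lceil w^{1-\epsilon}\rceil$ points. We add cliques in stages $i=r,r-1,\dots,1$. Let $R_i$ consist of $H$ and the edges of all cliques added before stage $i$, and put $\Delta_i=\max(\Delta(R_i),w^{1-\gamma})$. In stage $i$ we treat the $i$-sets $S$ disjoint from $W$ independently. If $i=r$ and $S \in R_i$, we extend $S$ to a clique by random points of $W$. If $i<r$, we apply the induction hypothesis to the graph $\{f \subseteq W: S \cup f \in R_i\}$ on $W$, and add $S$ to each member of the resulting list. After the last stage, we add the list of Lemma~\ref{dense} on $W$.

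Suppose a divisible vector is supported on edges of $R_i$ having at most $i$ points outside $W$. Its entries on edges through $S$ form a divisible vector of strength $r-i$ on $W$. The cliques for $S$ can cancel these entries without affecting those for another $S$. What remains is divisible, and is supported on edges of $R_{i-1}$ with at most $i-1$ points outside $W$. Hence $\cG_0$ generates all divisible vectors on $H$.

To bound the load, fix an $(r-1)$-set $T$ and put $T_0=T\setminus W$. In stage $i$, only sets $S \supseteq T_0$ give cliques through $T$. Each gives at most $\Lambda\Delta_i$ of them, by (b) when $i<r$, since $|T \cap W| \ge r-i-1$. By (c), the expected total is at most
$$\Lambda\sum_{e \in R_i}|W|^{-|T \setminus e|}+\Lambda\,(w/|W|)^{i-|T_0|}\,|W|^{1-\gamma} \le \Lambda w^{t\epsilon}\Delta_i.$$
By Lemma~\ref{tail}, we can fix an outcome of stage $i$ whose load, and hence $\Delta_{i-1}$, is at most $\Lambda w^{t\epsilon}\Delta_i$. Therefore $\cG_0$ has load at most $\Lambda(w^{1-\gamma+t^2\epsilon}+w^{1-\epsilon}) \le w^{1-\beta}$.

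Now apply one uniformly random permutation of the points to $H$, the system of cliques $Q_f$, and $\cG_0$. Let $\cG$ consist of $\cG_0$ and $\cL(R)$. By Lemma~\ref{focus}, (a) holds and (b) is likely. The list $\cG_0$ has at most $w^{r-\beta}$ members, each uniformly distributed. The members of $\cL(R)$ arising from $e$ are small in number, and their joint distribution is invariant under permutations fixing the points of $e$. This gives (c). Finally, condition on (b), which at most doubles the expectations.
\end{proof}

\section{Absorbers for signed designs}

We return to strength $t$. Let $G$ be a host on $w$ points. A \emph{tiling} of $G$ is a packing by sets of small size, called \emph{tiles}, which covers $G$. It comes with certain sets of tiles, called \emph{tests}, and certain \emph{degenerate} sets of points. We use two kinds.

\begin{itemize}
\item In a \emph{trivial tiling}, the tiles are the edges and no set is degenerate. There are at most $v^{O(1)}$ tests, each of size at least $|V|$. They include each nonempty set consisting of all the edges through a $(t-1)$-set.

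\item In a \emph{polynomial tiling} of a patch $K_u(m|V|)$, the points are identified with $[um] \times V$, each group being a union of $m$ sets $\{i\}\times V$. Fix distinct $z_i \in \F_q$ for $i \in [um]$. The tiles are the sets $\{(i,y(z_i)): i \in [um]\}$ for $y \in V[z]$ of degree less than $t$, and we identify a tile with its polynomial. The tests are the sets $\{y+g\xi: \xi \in V\}$, where $y$ is a tile and $g \in \F_q[z]$ is nonzero of degree less than $t$. A set of points $(i,x_i)$ with distinct $i$ is degenerate if its size is between $t+1$ and $2t$ and $\sum a_ix_i=0$ for some scalars $a_i$, all nonzero.
\end{itemize}

In both cases, the tiles through a $(t-1)$-set form a test if there are any. Any $t+1$ points of a tile are degenerate. Also, a given set extends to a degenerate set by one more point in at most $\Lambda$ ways.

A set of tiles is \emph{$\theta$-sparse} if it contains at most a fraction $\theta$ of each test. The edges in such tiles form a graph of load at most $\Lambda\theta w$. From now on, $\theta$ satisfies $1/|V| \le \theta \le v^{-c}$ for some constant $c>0$. Our goal is an omni-absorber in the sense of \cite{DP}.

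\begin{thm}
\label{absorb}
Let $Z$ be a $\theta$-sparse set of tiles, and let $\cG$ be a list of cliques of $G$ with load at most $\theta w$. There is a set $\cA$ of cliques of $G$ such that:
\begin{enumerate}
\item[(a)] the edges of the members of $\cA$ all lie in different tiles, and these tiles form a $\Lambda\theta$-sparse set disjoint from $Z$;
\item[(b)] no member of $\cA$ contains a degenerate set; and
\item[(c)] $R+\sum\cA$ is decomposable for every graph $R \subseteq G$ which lies in the tiles of $Z$ and is congruent modulo $N$ to an integer combination of $\cG$.
\end{enumerate}
\end{thm}

Only a sparse part of the host is involved, so here a greedy process does work.

\begin{lemma}
\label{greedy}
Start with a $\theta$-sparse set of \emph{used} tiles. Consider a sequence of random trials, each claiming at most $\Lambda$ tiles, such that the expected number of claims on any one tile is at most $\Lambda\theta$. Certain outcomes of a trial are \emph{acceptable}, possibly depending on earlier outcomes, and claimed tiles become used. Suppose each trial is acceptable with probability at least $1/2$ whenever the used tiles are $\sqrt\theta$-sparse. Then all trials can be given acceptable outcomes so that the final set of used tiles is $\Lambda\theta$-sparse.
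\end{lemma}

\begin{proof}
Run the trials in turn, each conditioned on being acceptable, and stop if the used tiles cease to be $\sqrt\theta$-sparse. Conditioning at most doubles probabilities. By Lemma~\ref{tail}, a test of size $s$ is likely to receive at most $\Lambda(\theta s+1) \le \Lambda\theta s$ claims. If this holds for every test, the process does not stop early, because $\Lambda\theta<\sqrt\theta$.
\end{proof}

A \emph{gadget} is a $t$-graph on at most $4k^{t+2}$ vertices. Its \emph{old} vertices are points of $G$, and form the union of a small positive number of \emph{roots}, each an edge or clique of $G$. The other vertices are \emph{new}, as are the edges containing them. We require that the old vertices of any new edge lie in a single root.

\begin{lemma}
\label{embed}
Let $Z$ be $\theta$-sparse, and take a list of gadgets whose roots together have load at most $\theta w$. The gadgets can be embedded in $G$ one at a time, fixing old vertices, so that:
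\begin{itemize}
\item all new edges lie in different tiles, which form a $\Lambda\theta$-sparse set disjoint from $Z$;
\item no degenerate subset of a gadget contains one of its new vertices; and
\item the new vertices of each gadget avoid a prescribed set of at most $\Lambda$ points, which may depend on earlier choices.
\end{itemize}
\end{lemma}

\begin{proof}
A trial sends the new vertices to independent uniform points and claims the tiles of the new edges. Sorting by the number $j$ of old vertices, a given edge arises as a new edge at most $\sum_{j<t}\Lambda\theta w^{t-j}w^{-(t-j)} \le \Lambda\theta$ times in expectation. A tile contains at most $\Lambda$ edges, so the same bound holds for tiles.

A new vertex shares a group with another vertex of its gadget with probability at most $2(4k^{t+2})^2/u_0<1/4$. For each of the other requirements, reveal one relevant new vertex last. This shows that a forbidden point or degenerate set occurs with probability at most $\Lambda/w$, and a used tile is claimed with probability at most $\Lambda\sqrt\theta$. If none of these events occurs, two new edges cannot lie in one tile, since their union would contain a degenerate set with a new vertex. Apply Lemma~\ref{greedy}.
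\end{proof}

Our basic gadget is the clique exchange of Keevash \cite{K24}, and the proof below adapts his splitting and elimination steps. Take a prime $p \in [k,2k]$ and view $K_k(p)$ on $[k] \times \F_p$. It has one decomposition by the polynomials of degree less than $t$, and a second by the monic polynomials of degree $t$. Cliques from different decompositions share at most $t$ points.

An \emph{exchange} on a clique $Q$ is a copy of this graph whose only root $Q$ belongs to the first decomposition. Write $\cP(Q)$ for the rest of the first decomposition and $\cP'(Q)$ for the second. Then
\begin{equation}
\label{exch}
Q=\sum\cP'(Q)-\sum\cP(Q).
\end{equation}
The members of $\cP(Q)$ have only new edges. Each edge $f$ of $Q$ lies in one member $Q[f]$ of $\cP'(Q)$, and $Q[f] \cap Q=f$.

\begin{proof}[Proof of Theorem~\ref{absorb}]
We apply Lemma~\ref{embed} in four rounds, each time avoiding $Z$ and all tiles used before. In every gadget, each $(t-1)$-subset of a clique other than a root lies in a new edge. So the cliques produced in one round have load at most $\Lambda\theta w$, and each may be used as a root $\Lambda$ times later on.

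\emph{Round 1.} Extend each $B \in \cG$ to a complete subgraph $B^+$ of $G$ on $k+t$ points.

A \emph{port} is a pair $(e,B)$ with $e$ an edge of $B^+$. A clique is \emph{marked} by choosing a port $(e,\cdot)$ for each of its edges $e$. We use two kinds of marked clique. The first is a $k$-subset of $B^+$ with all marks of the form $(e,B)$. For the second, suppose $B$ and $B'$ are consecutive among the members of $\cG$ containing an edge $e$. We take $B$ marked as before, except that $e$ is marked $(e,B')$. Each port belongs to at most $\Lambda$ marked cliques.

Let $R$ be as in (c). Differences of marked cliques can move weight between the ports $(e,B)$ with $e \subset B$. So some combination of marked cliques has, modulo $N$, weight $1$ on one port of each edge of $R$ and weight $0$ on all other ports. Reduce its coefficients to $\{0,\dots,N-1\}$. The error at a port $(e,B)$ is now a small multiple of $N$, and Lemma~\ref{decode} corrects it inside $B^+$. We obtain these weights exactly, with coefficients bounded in absolute value by a small integer $\Lambda_1$ independent of $R$.

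Make $\Lambda_1$ positive and $\Lambda_1$ negative copies of each marked clique, and call them \emph{slots}. We have shown that $R$ is the signed sum of a set of \emph{active} slots, in which each port has at least as many positive slots as negative ones.

\emph{Round 2.} Place an exchange on each negative slot $Q$. The positive slots and the members of the families $\cP(Q)$ are called \emph{donors}. An \emph{assignment} for a clique $Y \in \cP'(Q)$ chooses a donor for each edge $f$ of $Y$, as follows. If $f \not\subset Q$, it is the member of $\cP(Q)$ containing $f$. If $f \subset Q$, it is any positive slot with the same port at $f$ as $Q$. The second case occurs for at most one $f$, so $Y$ has at most $\Lambda$ assignments. Different edges of $Y$ receive different donors, and each donor appears in at most $\Lambda$ assignments overall.

\emph{Round 3.} Place an exchange on each donor $D$. Its new vertices are to avoid every $Y$ to which $D$ can be assigned, and all earlier exchanges on donors which can be assigned to such a $Y$. For an assignment for $Y$, put $P_f=D[f]$, where $D$ is the donor of $f$. The sets $P_f \setminus f$ are then disjoint from each other and from $Y$.

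\emph{Round 4.} For each $Y$ and each assignment, place one gadget with roots $Y$ and the $P_f$. It consists of an exchange on $Y$ and an exchange on each $P_f$, where the clique $P_f[f]$ is identified with $Y[f]$ and no other vertices are identified. By (\ref{exch}),
\begin{equation}
\label{bundle}
\sum_f P_f-Y=(\text{a sum of cliques})-\sum_f\sum\cP(P_f)-\sum\big(\cP'(Y)\setminus\{Y[f]:f \subset Y\}\big).
\end{equation}
The exchange on $P_f$ shares with the exchange on $Y$ only the edges of $Y[f]$, and shares no edge with the exchange on another $P_{f'}$. So the cliques subtracted in (\ref{bundle}) are edge-disjoint, and all their edges are new.

Let $\cA$ consist of these subtracted cliques from all gadgets of Round 4, together with the families $\cP(D)$ from Round 3. Then (a) holds. A member of $\cA$ has fewer than $t$ old vertices, so (b) holds too.

For (c), write $R$ as the signed sum of its active slots. At each port, match the active negative slots to distinct active positive slots. This selects an assignment for each $Y \in \cP'(Q)$ with $Q$ active, and no pair $(D,f)$ is selected twice. Expand the active negative slots by (\ref{exch}), and then expand every donor now present by (\ref{exch}). Group each term $-Y$ with its cliques $P_f$, and apply (\ref{bundle}). This expresses $R$ as a sum of cliques minus distinct members of $\cA$. Hence $R+\sum\cA$, which is a graph by (a), is a sum of cliques.
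\end{proof}

\section{Incomplete designs in a patch}

An absorber will take edges away from the patches. We show that the damage can be repaired using a fixed subgraph, which may be much sparser than the set of edges taken.

\begin{thm}
\label{repair}
Each patch $X$, on $w$ points say, has a subgraph $R_X$ with $\Delta(R_X) \le \Lambda w^{1-1/(3t)}$ and the following property. For every $F \subseteq X-R_X$ with $\Delta(F) \le \theta w$, there is an $R' \subseteq R_X$ such that $X-F-R'$ is decomposable.
\end{thm}

The main step is to modify the template so that it contains prescribed cliques. Local modification of an algebraic template is an idea from \cite{K14}.

\begin{lemma}
\label{insert}
Consider a polynomial tiling of a patch $X$ and a $\theta$-sparse set $Z$ of tiles. Let $\cA$ satisfy {\rm(a)} and {\rm(b)} of Theorem~\ref{absorb}. Then the edges of $X$ outside the tiles of $Z$ have a decomposition into cliques which includes $\cA$.
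\end{lemma}

\begin{proof}
A \emph{word} is a set $\{(i,x_i): i \in [um]\}$. It induces a copy of $K_u(m)$ in $X$, and by symmetry this copy has a decomposition including any one of its cliques. So it suffices to replace the tiles outside $Z$ by words covering the same $t$-sets once each, with the members of $\cA$ lying in different words. The tiles containing edges of a member $Q$ of $\cA$ are said to be \emph{reserved} for $Q$. All polynomials named below have degree less than $t$.

Write $Q=\{(i,x_i): i \in I\}$. Choose a tile $y$ and a vector $\xi \in V$ uniformly and independently, and put
$$d_i=x_i-y(z_i)-z_i^t\xi \qquad (i \in I).$$
For $f \in \F_q[z]$, let $I_f=\{i \in I: f(z_i)=z_i^t\}$, so that $|I_f| \le t$. Let $\cB_f$ consist of the tiles
\begin{equation}
\label{box}
y+f\xi+\sum_{i \in I_f}g_id_i, \qquad g_i \in \F_q[z].
\end{equation}
Altogether there are at most $\Lambda$ such expressions.

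Suppose that $\xi \ne 0$ and the expressions (\ref{box}) give distinct tiles. Each $\cB_f$ is a transversal design whose groups are cosets of the span of $\{d_i: i \in I_f\}$. Translating its $i$th group by $d_i$, for each $i \in I_f$, does not change the $t$-sets it covers. Do this for every $f$. Let $\sigma$ be the map on points sending $(i,y(z_i)+z_i^t\xi)$ to $(i,x_i)$ for $i \in I$, and fixing all other points. The translation turns $y+f\xi$ into $\sigma(y+f\xi)$, so these words are now present for all $f$. The words $y+f\xi$ and the words $y+(z^t+f)\xi$ cover the same $t$-sets, and so the same is true of their images under $\sigma$. Replace the first family of images by the second. The word $\sigma(y+z^t\xi)$ contains $Q$.

It remains to make these choices so that different members of $\cA$ use different tiles, none in $Z$. We apply Lemma~\ref{greedy}, with $Z$ and the reserved tiles used at the start.

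Fix an expression (\ref{box}), and choose a $t$-set $I'$ with $I_f \subseteq I' \subseteq I$. Let $y_0$ be the reserved tile through the points of $Q$ indexed by $I'$. The expression takes the value $y_0$ at $(y,\xi)=(y_0,0)$. It is an affine function of $\xi$ and the coefficients of $y$, and its linear part is given by a matrix over $\F_q$. Hence it is uniformly distributed on $y_0+E \otimes V$, for some space $E$ of polynomials over $\F_q$. If $E=0$, the tile is reserved for $Q$. The trial for $Q$ claims the tiles given by the expressions with $E \ne 0$.

For $E \ne 0$, each coset of $E \otimes V$ is a disjoint union of tests. So a claimed tile lies in a given $\sqrt\theta$-sparse set with probability at most $\sqrt\theta$. Likewise, at most a fraction $\Lambda\theta$ of each coset is reserved. There are at most $\Lambda$ spaces $E$, and each reserved tile belongs to just one $Q$. It follows that the expected number of claims on any tile is at most $\Lambda\theta$.

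Finally, consider the difference of two distinct expressions (\ref{box}). If they have the same $g_i$, where $g_i=0$ for $i \notin I_f$, the difference vanishes only when $\xi=0$. Otherwise, one of its coefficients has the form
$$a\xi+\sum_i a_ix_i-\sum_i a_iy(z_i),$$
with between $1$ and $2t$ of the scalars $a_i$ nonzero. If the last sum is not identically zero in $y$, this coefficient is uniform in $V$. If it is identically zero, then more than $t$ of the $a_i$ are nonzero, and $\sum a_ix_i \ne 0$ because $Q$ contains no degenerate set. In every case, the difference vanishes with probability at most $1/|V|$.

Thus, with probability at least $1/2$, we have $\xi \ne 0$, the tiles (\ref{box}) are distinct, and no claimed tile is used. Lemma~\ref{greedy} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{repair}]
Take $H \subseteq X$ from Lemma~\ref{core}. Using Lemma~\ref{embed} with a trivial tiling, extend each $e \in H$ to $N$ cliques $C_{e,1},\dots,C_{e,N}$, so that all the graphs $C_{e,j}-e$ are edge-disjoint. Let $R_X$ be the union of these graphs. It has the required load.

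Let $F$ be given. We may assume $\theta \ge w^{-1/(3t)}$. By Lemma~\ref{focus}, $F$ differs from a vector $J$ supported on $H$ by a combination of a list of load at most $\Lambda\theta w$. Let $j_e \in \{0,\dots,N-1\}$ be the residue of $J(e)$ modulo $N$, and put
$$R'=\sum_{e \in H}\sum_{j \le j_e}(C_{e,j}-e).$$
Then $F':=F+R'$ is a graph of load $\Delta \le \Lambda\theta w$. Modulo $N$, it is a combination of a list $\cG_1$ of cliques with load at most $\Lambda\theta w$.

Take a polynomial tiling of $X$, after permuting each set $\{i\} \times V$ independently at random. Let $Z$ be the set of tiles containing an edge of $F'$. We claim it is likely that $Z$ is $\Lambda\theta$-sparse. Fix a test $\{y+g\xi\}$ and $t$ indices in $[um]$. One of these indices, say $i$, has $g(z_i) \ne 0$. Condition on all permutations except the $i$th. The tiles of the test have distinct $i$th points, and for each tile at most $\Delta$ positions of that point give an edge of $F'$ on the chosen indices. So $s$ or more of the tiles contain such an edge with probability at most
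$$\binom{|V|}{s}\frac{\Delta^s}{|V|(|V|-1)\cdots(|V|-s+1)}=\frac{\Delta^s}{s!}.$$
Taking $s=\lceil 3\Delta+(\log v)^2\rceil$ and summing over the choices of indices proves the claim. Fix such a tiling.

Let $X_Z$ be the part of $X$ inside the tiles of $Z$. Decomposing each of these tiles gives a list $\cG_2$ of load at most $\Lambda\theta w$ with sum $X_Z$. Apply Theorem~\ref{absorb} to $Z$ and the union of $\cG_1$ and $\cG_2$, with $\Lambda\theta$ in place of $\theta$. It gives $\cA$ such that $X_Z-F'+\sum\cA$ is decomposable. By Lemma~\ref{insert}, so is $X-X_Z-\sum\cA$. The sum of these two graphs is $X-F-R'$.
\end{proof}

\section{Proof of the main result and discussion}

We set aside the leave and the subgraphs $R_X$ as a hole, and prepare an absorber for it.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $G$ be the complete $t$-graph on $v$ points. It is divisible by (\ref{div}). Take the patches and the graph $L$ from Theorem~\ref{patches}, and put $R=L+\sum_X R_X$. A $(t-1)$-set lies in edges of at most $v/|V|$ patches, and each patch has at most $\Lambda|V|$ points. So $\Delta(R) \le v^{1-c}$ for some constant $c>0$. By Theorem~\ref{signed}, there is a list $\cG$ generating all divisible vectors on $R$, with load at most $\theta v$. Here we can take $\theta=v^{-c'}$ for any sufficiently small constant $c'>0$.

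Give $G$ a trivial tiling with the following extra tests: for each patch $X$ and each $(t-1)$-set $T$, the edges of $X$ through $T$, provided there are any. If $c'$ is small enough, then $\theta \ge 1/|V|$ and $R$ is $\theta$-sparse. Apply Theorem~\ref{absorb} with $Z=R$, and put $A=\sum\cA$. The graph $A$ avoids $R$, so it is the union of the graphs $F_X:=A \cap X \subseteq X-R_X$. Because of the extra tests, $\Delta(F_X) \le \Lambda\theta|V|$.

By Theorem~\ref{repair}, there are $R'_X \subseteq R_X$ such that every $X-F_X-R'_X$ is decomposable. Put $R'=L+\sum_X R'_X$, so that
$$G=\sum_X(X-F_X-R'_X)+A+R'.$$
Both $G$ and all the terms on the right other than $R'$ are divisible. Hence $R'$ is divisible, and so it is an integer combination of $\cG$. By Theorem~\ref{absorb}(c), $A+R'$ is decomposable. Therefore $G$ is decomposable, and its cliques are the blocks of an $S(t,k,v)$.
\end{proof}

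We close with some remarks. The conditions (\ref{div}) hold whenever $v \equiv k$ modulo $k(k-1)\cdots(k-t+1)$. So, for every $k>t$, there is an $S(t,k,v)$ with $k<v \le \exp(O((\log k)^3))$.

Our threshold falls short of a polynomial in $k$, and the whole loss occurs in Theorem~\ref{gdd}. Every small quantity in the later sections is bounded by a power of $m\kappa$. The three logarithms in the exponent come from the size of $\ell$ in Lemma~\ref{trace}, the degree $a$ of the ring, and the number of times that lemma is applied. If Theorem~\ref{gdd} held with $m \le U^{O(1)}$, the same proof would give the following.

\begin{conj}
For each $t \ge 3$ there is a constant $C$ such that an $S(t,k,v)$ exists whenever $k>t$, $v \ge k^C$, and $(\ref{div})$ holds.
\end{conj}

A first step would be a version of Lemma~\ref{trace} whose group size is polynomial in $u$, even when $u-t$ has many small prime factors.

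\end{document}
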